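# A three series theorem for pairwise independent random variables and the coefficients of bounded orthogonal series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the sequences of laws $(F_n)$ such that $\sum X_n$ converges a.s. whenever the $X_n$ are pairwise independent and $X_n$ has law $F_n$. Kolmogorov's three conditions must be supplemented by a fourth, $W<\infty$, where $W$ is computed from truncated second moments by a recursion on intervals. The criterion is the same for 3-wise independence, while for 4-wise independence the three series suffice. We also show that $\sum a_n\Phi_n$ converges a.e. for all orthonormal systems as soon as it does for those with values $\pm1$.

*Mathematics Subject Classification: 60G50, 60F15, 42C15.*

**1. Introduction.** Our purpose is to describe all sequences $(F_n)$ of probability laws on $\mathbb R$ for which

$$\sum X_n \text{ converges a.s. whenever the } X_n \text{ are pairwise independent and } X_n \text{ has law } F_n. \tag{*}$$

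For mutually independent summands the answer is Kolmogorov's theorem. The series converges a.s. if

$$\sum P(|X_n|>1),\qquad \sum E(X_n;|X_n|\le1),\qquad \sum \operatorname{Var}\big(X_n1_{(|X_n|\le1)}\big)\qquad\text{converge}, \tag{K}$$

and it diverges a.s. otherwise.

Under pairwise independence (K) is not enough. For centered variables, the Rademacher–Menshov theorem gives the sufficient condition $\sum EX_n^2\log^2n<\infty$. The factor $\log^2n$ cannot be lowered. This was shown by Menshov for bounded orthonormal systems (see [5]) and by Kashin [4] for systems of modulus one. See Csörgő, Tandori and Totik [3] for pairwise independent variables, and Narayanan [6] for 3-wise independent random walks. These results do not decide (*) for an arbitrary sequence of laws.

Paszkiewicz [7], [8] characterized the coefficients for which

$$\sum a_n\Phi_n \text{ converges a.e. for every orthonormal system } (\Phi_n). \tag{**}$$

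Other proofs, by majorizing measures, are given by Bednorz [1] and Talagrand [10]. The divergent series of [7] are built by squeezing functions onto short intervals, so the construction controls neither their size nor their distribution. Tandori and Kashin also studied (**) for uniformly bounded systems. As far as we know, it has remained open whether this restriction changes the class of coefficients, and no characterization of (*) has been available.

One functional settles both questions.

**1.1. Notation.** For $k\ge0$ let $\mathcal D_k$ be the family of intervals $[i4^{-k},(i+1)4^{-k})$, $i\ge0$. The quarters of such an interval $I$, from left to right, are $I_0,I_1,I_2,I_3$.

Let $A_1,A_2,\dots$ be nonnegative random variables, possibly constants. Put

$$v_n(k)=E(A_n^2;\,A_n\le2^{-k}).$$

Assuming that $\sum_nv_n(0)<\infty$, define

$$t_n=\sum_{m<n}v_m(0),\qquad \nu_k(I)=\sum_{n:\,t_n\in I}v_n(k).$$

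For $K\ge1$ set $\rho_K=0$ on $\mathcal D_K$ and, for $I\in\mathcal D_k$ with $k<K$,

$$\rho_K(I)=\sqrt{\nu_k(I)}+\Big(\sum_{c=0}^3\rho_K(I_c)^2\Big)^{1/2}.$$

Finally,

$$W=\lim_{K\to\infty}\Big(\sum_{J\in\mathcal D_0}\rho_K(J)^2\Big)^{1/2}.$$

Given laws $F_n$, we let $X_n',X_n''$, $n\ge1$, be mutually independent, with $X_n'$ and $X_n''$ of law $F_n$, and we take $A_n=|X_n'-X_n''|$. If (K) holds, Kolmogorov's theorem applied to $\sum(X_n'-X_n'')$ gives $\sum P(A_n>1)<\infty$ and $\sum v_n(0)<\infty$. Thus $W$ is defined.

**1.2. Theorem.** *Let $(F_n)$ be any sequence of laws on $\mathbb R$.*

A. *Property (\*) holds if and only if (K) holds and $W<\infty$.*

B. *If (\*) fails, there are 3-wise independent variables $X_n$ with laws $F_n$ such that $\sum X_n$ diverges a.s.*

C. *If (K) holds, then $\sum X_n$ converges a.s. for all 4-wise independent variables with laws $F_n$.*

So the problem is solved for $r$-wise independence for every $r\ge2$.

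**1.3. Theorem.** *Let $(a_n)\in\ell_2$ be real, and let $W$ correspond to $A_n=|a_n|$.*

A. *If $W<\infty$, then (\*\*) holds in every $L_2$-space.*

B. *If $W=\infty$, there is an orthonormal system on $[0,1]$ with values $\pm1$ for which the partial sums of $\sum a_n\Phi_n$ are a.e. unbounded.*

C. *For a finite sequence with $\sum a_n^2=1$, the supremum of $\|\max_m|\sum_{n\le m}a_n\Phi_n|\|_2$ over all orthonormal systems is at most $5W$. For some system with values $\pm1$, the $L_1[0,1]$-norm of this maximum is at least $cW$, where $c>0$ is absolute.*

In particular, for $\sum a_n^2=1$ our condition $W<\infty$ is equivalent to Paszkiewicz's condition $Vh_B<\infty$, since by [7, Theorem 1.2] the latter is equivalent to (**). Our proofs do not use his theorem.

Divergent series are constructed in Sections 2–4, and convergence is proved in Section 5. Section 6 contains applications. The systems we construct are not Walsh or trigonometric systems, and we do not treat multiple series.

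The recursion in 1.1 is modelled on the operator $V$ of [7]. It has a dual form, related to the weakly majorizing measures of [1]. The maximum of $\sum\sqrt{p_c}\,x_c$ over probability vectors $(p_c)$ is $(\sum x_c^2)^{1/2}$ for $x_c\ge0$. Hence backward induction gives

$$W=\sup_\mu\ \sum_{k\ge0}\ \sum_{I\in\mathcal D_k}\sqrt{\mu(I)\,\nu_k(I)}, \tag{1}$$

where $\mu$ runs over probability measures on $[0,\infty)$.

For $P\subset\mathbb N$ we write $\nu_k^P$, $\rho_K^P$ and $W(P)$ when only the indices in $P$ are counted, the points $t_n$ being unchanged. Since $v_n(k)\le4^{-k}$, formula (1) gives

$$W(\{n\})\le2,\qquad W(P\cup Q)\le W(P)+W(Q),\qquad W(P)=\sup_{Q\subset P\text{ finite}}W(Q). \tag{2}$$

Also

$$\nu_l(I)\le\nu_k(I)\le2|I|\qquad\text{for }I\in\mathcal D_k,\ l\ge k. \tag{3}$$

Indeed, the last index with $t_n\in I$, if there is one, contributes at most $4^{-k}=|I|$, and the others contribute at most $|I|$ in total.

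We call $P$ *short* if it is finite and all $t_n$, $n\in P$, lie in one interval $J\in\mathcal D_0$. As $(t_n)$ is nondecreasing and bounded, there is $N_0$ such that all $t_n$, $n\ge N_0$, lie in one such interval.

Below, $\|\cdot\|$ is the $L_2$-norm, and a *sign* is a random variable uniform on $\{-1,1\}$.

**2. Fundamental lemma on signs with a prescribed bias.** We bias the signs according to the position of a random point $\tau$, and cancel the resulting correlations on a separate event. Cancellation of this kind goes back to Menshov. Here it is carried out with Gaussian signs and the sine transform familiar from Krivine's proof of Grothendieck's inequality.

**2.1. Fundamental Lemma.** *Let $P$ be finite and let $\mu$ be a probability measure on $[0,\infty)$. Let $b_n$, $n\in P$, be real Borel functions with $|b_n|\le1$ and $\int b_n\,d\mu=0$. Suppose that the matrix $G_{nm}=\int b_nb_m\,d\mu$ has operator norm at most $1/2$. Then there are 3-wise independent signs $\varepsilon_n$ such that, for all real $x_n$,*

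$$E\max_m\Big|\sum_{n\in P,\,n\le m}x_n\varepsilon_n\Big|\ \ge\ \frac12\int\sum_{n\in P,\,t_n<t}x_nb_n(t)\,d\mu(t).$$

*Proof.* Put $H_{nm}=\sin(\frac\pi2G_{nm})$. The $j$-th entrywise power of $G$ is a principal submatrix of $G^{\otimes j}$, so its norm is at most $2^{-j}$. Therefore $\|H\|\le\sinh(\pi/4)<1$. The diagonal of $H$ is nonnegative, so

$$R=\mathrm{Id}-H+\operatorname{diag}H$$

is positive definite and has unit diagonal. For a centered Gaussian vector $(g_n)$ with covariance $R$,

$$E\operatorname{sgn}g_n\operatorname{sgn}g_m=\tfrac2\pi\arcsin R_{nm}=-G_{nm},\qquad n\ne m.$$

Take $\tau$ with law $\mu$, independent of $(g_n)$, and toss an independent fair coin.

- On heads, choose $\eta_n=\pm1$ independently given $\tau$, with conditional means $b_n(\tau)$.
- On tails, put $\eta_n=\operatorname{sgn}g_n$.

Then

$$E\eta_n=0,\qquad E(\eta_n\mid\tau)=\tfrac12b_n(\tau),\qquad E\eta_n\eta_m=\tfrac12G_{nm}-\tfrac12G_{nm}=0\quad(n\neq m).$$

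Let $\varepsilon_n=\eta\,\eta_n$, where $\eta$ is one more independent sign. Every product of one, two or three distinct $\varepsilon_n$ has mean zero, so these signs are 3-wise independent.

The set $\{n\in P:t_n<\tau\}$ is an initial segment of $P$. Hence the maximum in the statement is at least $\sum_{t_n<\tau}x_n\eta_n$. Taking expectations finishes the proof. $\square$

**3. Consequences of the fundamental lemma for short sets.** In this section $P$ is a fixed short set, $J$ is its interval, and we write $\nu_k$ for $\nu_k^P$.

**3.1. Basic Lemma.** *Suppose that the $A_n$, $n\in P$, are independent. There are signs $\varepsilon_n$, which are uniform and 3-wise independent conditionally on $(A_n)$, such that*

$$E\max_m\Big|\sum_{n\in P,\,n\le m}\varepsilon_nA_n1_{(A_n\le1)}\Big|\ \ge\ c_0W(P)-1,$$

*where $c_0>0$ is absolute.*

By (2), $W(P)$ is finite. Choose a probability measure $\mu$ on $J$ for which the sum in (1) is at least $W(P)-1$. For $I\in\mathcal D_k$ with $I\subset J$, put

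$$w(I)=\sqrt{\mu(I)\,\nu_{3k}(I)}.$$

If $3k\le l\le3k+2$, the Cauchy–Schwarz inequality and $\nu_l\le\nu_{3k}$ give

$$\sum_{I'\in\mathcal D_l}\sqrt{\mu(I')\nu_l(I')}\le\sum_{I\in\mathcal D_k}w(I).$$

Thus, summing over all generations,

$$\sum_Iw(I)\ge\tfrac13\big(W(P)-1\big). \tag{4}$$

We have passed from $\nu_k$ to $\nu_{3k}$ so that only very small summands are used at generation $k$. This will keep the biases bounded.

**3.2. Definition.** An interval $I\in\mathcal D_k$, $I\subset J$, is *regular* if

1. $\mu(I_c)\ge\mu(I)/8$ for every $c$;
2. $\nu_{3k}(I_c)\ge\nu_{3k}(I)/32$ for every $c$;
3. $w(I)\ge8^{-k}$.

**3.3. Lemma.** *The sum of $w(I)$ over all intervals that are not regular is less than $240$.*

*Proof.* We use the identity

$$\sum_c\sqrt{p_cq_c}=1-\tfrac12\sum_c\big(\sqrt{p_c}-\sqrt{q_c}\big)^2 \tag{5}$$

for probability vectors $p,q$.

Put $s(I)=\sqrt{\mu(I)|I|}$. The differences $s(I)-\sum_cs(I_c)$ are nonnegative. They telescope, so their sum is at most $s(J)=1$. If condition 1 fails for $I$, then by (5) the difference at $I$ is at least

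$$\tfrac12\Big(\tfrac12-\tfrac1{\sqrt8}\Big)^2s(I)\ge\frac{s(I)}{100}.$$

By (3), $w(I)\le\sqrt2\,s(I)$. So these intervals contribute at most $100\sqrt2$.

Next,

$$\sum_cw(I_c)\le\sum_c\sqrt{\mu(I_c)\nu_{3k}(I_c)}\le w(I).$$

Hence the differences $w(I)-\sum_cw(I_c)$ are nonnegative, with sum at most $w(J)\le\sqrt2$. If condition 1 holds and condition 2 fails, then by (5) the difference at $I$ is at least

$$\tfrac12\Big(\tfrac1{\sqrt8}-\tfrac1{\sqrt{32}}\Big)^2w(I)=\frac{w(I)}{64}.$$

These intervals contribute at most $64\sqrt2$.

The intervals for which condition 3 fails contribute at most $\sum_k4^k8^{-k}=2$. $\square$

**3.4. Proof of Lemma 3.1.** By (4) and Lemma 3.3 there is a finite family $\mathcal R$ of regular intervals with

$$\sum_{I\in\mathcal R}w(I)\ge\tfrac13W(P)-241. \tag{6}$$

For $I\in\mathcal R\cap\mathcal D_k$ and $c=0,2$, put

$$m(I,c)=\sum_{n\in P,\ t_n\in I_c}A_n^2\,1_{(A_n\le8^{-k})}.$$

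By regularity its mean satisfies

$$\bar m=\nu_{3k}(I_c)\ge\frac{\nu_{3k}(I)}{32}\ge\frac{w(I)^2}{32}\ge\frac{64^{-k}}{32}.$$

Its variance is at most $64^{-k}\bar m\le32\bar m^2$. By the Paley–Zygmund inequality, $m(I,c)\ge\bar m/2$ with probability at least $1/132$.

Call $I$ *available* if $m(I,c)\ge\nu_{3k}(I)/64$ for both $c=0$ and $c=2$. The two sums are independent, so

$$P(I\text{ is available})\ge132^{-2}. \tag{7}$$

Now fix the values of $(A_n)$. For each available $I\in\mathcal D_k$ define $u_I\in L_2(\mu)$ and $y_I\in\ell_2(P)$ by

$$u_I=\frac{1_{I_1}}{\mu(I_1)}-\frac{1_{I_3}}{\mu(I_3)},\qquad
y_I(n)=A_n1_{(A_n\le8^{-k})}\left(\frac{1_{I_0}(t_n)}{m(I,0)}-\frac{1_{I_2}(t_n)}{m(I,2)}\right).$$

Then $\int u_I\,d\mu=0$ and $\sum_nA_ny_I(n)=0$.

Suppose that $I'\subsetneq I$. Then $u_I$ is constant on $I'$, and $y_I(n)$ is a constant multiple of $A_n$ on the support of $y_{I'}$. For disjoint intervals the supports are disjoint. Hence $(u_I)$ and $(y_I)$ are both orthogonal families. Moreover,

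$$\|u_I\|^2\le\frac{16}{\mu(I)},\qquad \|y_I\|^2\le\frac{128}{\nu_{3k}(I)},\qquad |u_I|\le\frac8{\mu(I)},\qquad |y_I|\le\frac{64\cdot8^{-k}}{\nu_{3k}(I)}. \tag{8}$$

Define

$$b_n(t)=\frac1{512}\sum_{I\text{ available}}w(I)\,u_I(t)\,y_I(n).$$

These functions have mean zero. By orthogonality and (8), their Gram matrix has norm at most $16\cdot128/512^2<1/2$.

The term of $I$ can be nonzero only if $t$ and $t_n$ lie in different quarters of $I$. For given $t$ and $n$, this happens for at most one $I$. By (8) and condition 3,

$$|b_n(t)|\le\max_I\frac{8^{-k}}{w(I)}\le1.$$

So Lemma 2.1 applies.

The sum $\sum_{t_n<t}A_ny_I(n)$ equals $1$ for $t\in I_1$ and $0$ for $t\in I_3$. Its integral against $u_I\,d\mu$ is therefore $1$. Note also that $b_n=0$ if $A_n>1$. With $x_n=A_n1_{(A_n\le1)}$, Lemma 2.1 gives signs for which the conditional expectation of the maximum is at least

$$\frac1{1024}\sum_{I\text{ available}}w(I).$$

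The law of the signs is an explicit Borel function of $(A_n)$. Taking expectations and using (6) and (7), we obtain the lemma with $c_0=(3\cdot1024\cdot132^2)^{-1}$. $\square$

**4. The construction of a divergent series for $W=\infty$.** We use here the upper estimate of Lemma 5.1, whose proof does not depend on this section.

**4.1. Lemma.** *Let the $A_n$ be independent, with $\sum P(A_n>1)<\infty$ and $W=\infty$. From $(A_n)$ and independent auxiliary randomness one can construct signs $\varepsilon_n$, uniform and 3-wise independent conditionally on $(A_n)$, such that the partial sums of $\sum\varepsilon_nA_n$ are a.s. unbounded.*

*Proof.* By (2), we can divide $\{n\ge N_0\}$ into consecutive finite blocks $P_1,P_2,\dots$ with $c_0W(P_l)\ge2l$. These blocks are short.

Apply Lemma 3.1 in each block, with independent auxiliary randomness in different blocks. Use independent signs for $n<N_0$. Conditionally on $(A_n)$, a product of at most three distinct signs factorizes over the blocks and has mean zero. So all the signs together are conditionally 3-wise independent.

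Let $M_l$ be the maximum in Lemma 3.1 for the block $P_l$. The variables $\varepsilon_nA_n$ are symmetric and pairwise independent. By Lemmas 3.1 and 5.1,

$$EM_l\ge\tfrac12c_0W(P_l)\ge l,\qquad \|M_l\|\le5W(P_l).$$

The Paley–Zygmund inequality gives $P(M_l\ge l/2)\ge c_0^2/400$. The $M_l$ are independent, so a.s. $M_l\ge l/2$ infinitely often. Also, a.s. $A_n\le1$ for all large $n$. The assertion follows. $\square$

**4.2. Divergence in Theorem 1.2.** If (K) fails, independent variables give an a.s. divergent series. Suppose that (K) holds and $W=\infty$. Take the signs of Lemma 4.1 for $A_n=|X_n'-X_n''|$, with auxiliary randomness independent of all $X_n',X_n''$. Put

$$X_n=\tfrac12(X_n'+X_n'')+\tfrac12\varepsilon_nA_n.$$

Thus $X_n$ is the larger of $X_n',X_n''$ if $\varepsilon_n=1$, and the smaller if $\varepsilon_n=-1$.

Any three of the signs are independent of one another and of $(X_m',X_m'')_{m\ge1}$. Hence any three of the $X_n$ are independent, and $X_n$ has law $F_n$. The series $\sum(X_n'+X_n'')$ converges a.s. by (K). So the partial sums of $\sum X_n$ are a.s. unbounded.

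**4.3. Divergence in Theorem 1.3.** Apply Lemma 4.1 to the constants $A_n=|a_n|$. Put $\Phi_n=\varepsilon_n$ if $a_n\ge0$, and $\Phi_n=-\varepsilon_n$ otherwise. Every probability law on $\{-1,1\}^{\mathbb N}$ can be realized on $[0,1]$ with Lebesgue measure. This proves part B.

For the lower bound in part C, omit the zero coefficients. The index set is then short, and Lemma 3.1 gives the bound $c_0W-1$. Independent signs give $E|\sum a_n\varepsilon_n|\ge1/\sqrt3$. The larger of these two bounds is at least $cW$.

**5. The proof of convergence for $W<\infty$.** We treat two cases together:

- (α) $Z_n=a_n\Phi_n$ with $(\Phi_n)$ orthonormal, and $A_n=|a_n|$;
- (β) the $Z_n$ are symmetric and pairwise independent, and $A_n=|Z_n|$.

Put $Z_n^k=Z_n1_{(A_n\le2^{-k})}$. In both cases, for fixed $k$ the $Z_n^k$ are orthogonal, and $\|Z_n^k\|^2=v_n(k)$.

**5.1. Lemma.** *In cases (α) and (β), for every short set $P$,*

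$$\Big\|\max_m\Big|\sum_{n\in P,\,n\le m}Z_n^0\Big|\Big\|\le5W(P).$$

*Proof.* For $I\in\mathcal D_k$ put

$$S(I)=\sum Z_n^k,\qquad R(I)=\sum|Z_n^k-Z_n^{k+1}|,\qquad M(I)=\max_m\Big|\sum_{n\le m}Z_n^k\Big|,$$

where all sums are restricted to $n\in P$ with $t_n\in I$. Write $\nu=\nu_k^P(I)$.

A partial sum over $I$ consists of some complete quarters and a partial sum over one more quarter. Therefore

$$M(I)\le R(I)+\sum_c|S(I_c)|+\max_cM(I_c). \tag{9}$$

Orthogonality gives $\sum_c\|S(I_c)\|\le2\sqrt\nu$.

A term of $R(I)$ vanishes unless $2^{-k-1}<A_n\le2^{-k}$, and in that case $A_n\le2^{k+1}A_n^2$. By (3),

$$2^{k+1}\nu\le\sqrt{8\nu}.$$

In case (α), the triangle inequality now gives $\|R(I)\|\le\sqrt{8\nu}$. In case (β), $ER(I)\le\sqrt{8\nu}$, while pairwise independence gives $\operatorname{Var}R(I)\le\nu$. In both cases $\|R(I)\|\le3\sqrt\nu$. Hence

$$\|M(I)\|\le5\sqrt{\nu_k^P(I)}+\Big(\sum_c\|M(I_c)\|^2\Big)^{1/2}.$$

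Let $J$ be the interval of $P$. By backward induction and Minkowski's inequality,

$$\|M(J)\|\le5\rho_K^P(J)+\Big(\sum_{I\in\mathcal D_K}\|M(I)\|^2\Big)^{1/2}\le5W(P)+|P|\,2^{-K}.$$

Let $K\to\infty$. $\square$

**5.2. Lemma.** *If $W<\infty$, then $W(\{n\ge N\})\to0$ as $N\to\infty$.*

*Proof.* Otherwise $W(\{n\ge N\})>2\delta$ for some $\delta>0$ and all $N$. We construct integers $0=k_1<k_2<\cdots$ and probability measures $\mu_l$ with

$$\sum_{k_l\le k<k_{l+1}}\ \sum_{I\in\mathcal D_k}\sqrt{\mu_l(I)\nu_k(I)}>\delta. \tag{10}$$

Given $k_l$, choose $N$ so that $k_l(\sum_{n\ge N}v_n(0))^{1/2}<\delta$. By the Cauchy–Schwarz inequality, the generations $k<k_l$ contribute less than $\delta$ to the sum (1) for $\{n\ge N\}$, whatever $\mu$ is. So some $\mu_l$ and $k_{l+1}$ satisfy (10).

Using $\mu=(\mu_1+\dots+\mu_L)/L$ in (1), we get $W\ge\delta\sqrt L$ for every $L$. This is a contradiction. $\square$

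**5.3. Proof of Theorem 1.3.** If $W<\infty$, Lemmas 5.1 and 5.2 and monotone convergence show that

$$\Big\|\sup_{m\ge N}\Big|\sum_{n=N}^mZ_n^0\Big|\Big\|\longrightarrow0.$$

So $\sum Z_n^0$ converges a.e., in both cases (α) and (β). In case (α) we have $Z_n^0=a_n\Phi_n$ for large $n$, which proves part A. The upper bound in part C is Lemma 5.1. The rest was proved in 4.3. $\square$

**5.4. Proof of Theorem 1.2.** Assume (K), and let the $X_n$ be pairwise independent with laws $F_n$. Take a mutually independent sequence $(X_n')$ with the same laws, independent of $(X_n)$.

The variables $Z_n=X_n-X_n'$ fall under case (β), and $|Z_n|$ has the law of $A_n$. Almost surely, $\sum X_n'$ converges and $Z_n=Z_n^0$ for large $n$. So it suffices to prove that $\sum Z_n^0$ converges a.s. For $W<\infty$ this was shown in 5.3. Together with 4.2, this proves parts A and B.

Part C is a classical fourth moment argument (compare [2, §12]). If the $X_n$ are 4-wise independent, so are the $Z_n$. Keep the notation of Lemma 5.1, and put

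$$Y(I)=R(I)+\sum_c|S(I_c)|.$$

A sum of centered, 4-wise independent variables, bounded by $2^{-k}$ and with total variance at most $\nu$, has fourth moment at most

$$3\nu^2+4^{-k}\nu\le7\cdot4^{-k}\nu.$$

This applies to $S(I_c)$ and to $R(I)-ER(I)$. Also $(ER(I))^4\le64\nu^2\le128\cdot4^{-k}\nu$. Hence

$$EY(I)^4\le C4^{-k}\nu_k^P(I).$$

Iterating (9) gives $M(J)\le\sum_k\max_{I\in\mathcal D_k}Y(I)$. Therefore

$$\|M(J)\|_4\le\sum_{k\ge0}\Big(\sum_{I\in\mathcal D_k}EY(I)^4\Big)^{1/4}\le C'\Big(\sum_{n\in P}v_n(0)\Big)^{1/4}.$$

Since $\sum v_n(0)<\infty$, the series $\sum Z_n^0$ converges a.s., as in 5.3. $\square$

**6. Applications.** First we show that prescribing a common distribution for the orthonormal functions never changes the class of coefficients.

**6.1. Corollary.** *Let $F$ be any law with mean $0$ and variance $1$, and let $(a_n)\in\ell_2$ be real. If (\*\*) fails, there is a 3-wise independent orthonormal sequence, all of whose members have law $F$, for which $\sum a_n\Phi_n$ diverges a.e.*

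*Proof.* By 4.3 there are 3-wise independent signs such that $\sum a_n\varepsilon_n$ diverges a.s. Let $\xi_n,\xi_n'$ be mutually independent, of law $F$, and independent of the signs. Put

$$B_n=\tfrac12|\xi_n-\xi_n'|,\qquad \Phi_n=\tfrac12(\xi_n+\xi_n')+\varepsilon_nB_n.$$

As in 4.2, the $\Phi_n$ are 3-wise independent with law $F$.

Conditionally on the signs, Kolmogorov's theorem shows that $\sum a_n(\xi_n+\xi_n')$ and $\sum a_n\varepsilon_n(B_n-EB_1)$ converge a.s. So $\sum a_n\Phi_n$ differs from $EB_1\sum a_n\varepsilon_n$ by an a.s. convergent series. Since $EB_1>0$, it diverges a.s. $\square$

Next we extend Tandori's criterion for unconditional convergence (see [5] and [7, Theorem 1.4]) to arbitrary laws.

**6.2. Theorem.** *Suppose that a series of mutually independent variables with laws $F_n$ converges a.s. in every order. Then every rearrangement of $(F_n)$ has property (\*) if and only if*

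$$\sum_{k\ge0}\Big(\sum_nv_n(k)\Big)^{1/2}<\infty. \tag{11}$$

*Proof.* By (1) and the Cauchy–Schwarz inequality, in every order $W$ is at most the sum in (11). This proves sufficiency.

Suppose that (11) fails. For a finite block $P$ of consecutive indices $n\ge N_0$, put $s_l=\sum_{n\in P}v_n(l)$. Then $s_l\le1$. Each index changes the sum in (11) by at most $2$. So we can divide $\{n\ge N_0\}$ into consecutive blocks for which $\sum_l\sqrt{s_l}$ tends to infinity. Reordering one block does not move the points $t_n$ of the other blocks. By Theorem 1.2, it is enough to order each block so that

$$W(P)\ge\tfrac14\sum_l\sqrt{s_l}-6. \tag{12}$$

Take independent uniform variables $U_n\in[0,1]$, $n\in P$, and order $P$ by increasing $U_n$. The new point $t_n$ is $\theta(U_n)$, where

$$\theta(u)=t_{\min P}+\sum_{m\in P,\ U_m<u}v_m(0)$$

and $t_{\min P}$ refers to the original order. Let $\mu$ be the image of Lebesgue measure under $\theta$. It is carried by one interval of $\mathcal D_0$. Put

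$$D_l=\sup_Q\Big|\sum_{n\in P}v_n(l)\big(1_Q(U_n)-|Q|\big)\Big|,$$

the supremum being over intervals $Q\subset[0,1]$. Symmetrization and Doob's inequality give

$$ED_l\le8\Big(\sum_{n\in P}v_n(l)^2\Big)^{1/2}\le8\cdot2^{-l}.$$

Since $\theta$ is monotone, $\nu_l^P(I)\ge s_l\,\mu(I)-D_l$ for every interval $I$. Using $\nu_k^P\ge\nu_{4k}^P$, we obtain

$$\sum_{I\in\mathcal D_k}\sqrt{\mu(I)\nu_k^P(I)}\ \ge\ \sqrt{s_{4k}}-2^k\sqrt{D_{4k}}.$$

Now $\sum_k2^kE\sqrt{D_{4k}}\le2\sqrt8<6$, and $\sum_k\sqrt{s_{4k}}\ge\frac14\sum_l\sqrt{s_l}$. So (12) holds for some choice of the $U_n$. $\square$

**6.3. Example.** Let $1<p<2$, and let $\xi_n$ be pairwise independent and identically distributed, with $E\xi_1=0$ and $E|\xi_1|^p<\infty$. Then $\sum n^{-1/p}\xi_n$ converges a.s.

Indeed, (K) holds by the Marcinkiewicz–Zygmund theorem for independent variables. Let $\zeta$ be the difference of two independent copies of $\xi_1$. Then

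$$\sum_nv_n(k)=E\Big(\zeta^2\sum_{n\ge(2^k|\zeta|)^p}n^{-2/p}\Big)\le C_p\,2^{-k(2-p)}E|\zeta|^p.$$

So the sum in (11) is finite, $W<\infty$, and Theorem 1.2 applies. By Kronecker's lemma this contains the Marcinkiewicz–Zygmund strong law for pairwise independent variables, due to Rio [9].
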